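\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,latexsym,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{}

\newcommand{\proof}[1][]{\noindent{\it Proof{#1}: }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\vspace{5mm}}
\newcommand{\ON}{\operatorname}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\PP}{{\mathbf P}^1}
\newcommand{\br}{\ON{Br}}
\newcommand{\stab}{\ON{Stab}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}

\begin{document}

{\Large\bf\noindent
A homotopy principle for bifurcation braid monodromy\\[6mm]}
\begin{center}
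Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{Abstract.}
We compare the generically branched curves $y^d=x^m+(\text{terms of lower weight})$
with the Hurwitz space of all factorisations of their braid at infinity into half
twists. For $m\geq d$ the natural map from the algebraic to the topological space is
shown to be $\lceil m/d\rceil$-connected.

Hence in every degree the bifurcation braid monodromy group is the full Hurwitz
stabiliser, and for $m>d$ the monodromy is faithful. We deduce that algebraic families
account for the action on the base of all symmetries of hyperelliptic fibrations with a
Weierstrass section. The case of genus one answers a question of L\"onne.

\section*{introduction}

Two subgroups of a braid group are attached to an algebraic fibration over a line. The
first consists of the braids traced by the singular values in algebraic families. It is
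contained in the second, the stabiliser of the monodromy of the fibration under the
Hurwitz action, which depends on the topology only.

L\"onne \cite{L1} computed the first group for regular elliptic fibrations with fibres of
types $I_1,I_0^*$ and asked whether the two agree. He reduced the question to the
stabiliser of the tuple $(\s_1,\s_2,\s_1,\s_2,\dots)$ in $\br_3$, which he had
determined for at most six entries \cite{L2}. From five entries on this stabiliser has
infinite index, cf.\ \cite{J}, so even its finite generation is not evident.\\

We pose the question for all braid groups $\br_d$, and for spaces instead of groups.
Throughout we fix
$$
m\geq d\geq2,\qquad n=m(d-1),\qquad c=\lceil m/d\rceil .
$$
Let $A$ be the affine space of polynomials
$$
p\;=\;y^d-x^m+\sum_{i/m+j/d<1}u_{ij}\,x^iy^j .
$$
The discriminant of $p$ with respect to $y$ has degree $n$ in $x$. The \emph{bifurcation
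complement} $U\subset A$ is the set where its zeros are distinct, and these zeros define
the \emph{bifurcation braid monodromy} $\pi_1(U,p)\to\br_n$.

On the topological side consider all $n$-tuples of conjugates of $\s_1$ in $\br_d$ with
product $(\s_1\cdots\s_{d-1})^m$. The Hurwitz action of $\br_n$ on this set defines a
covering $H$ of the space of $n$-point subsets of $\CC$, the \emph{Hurwitz space}.
Each $p\in U$ has such a tuple $\phi_p$ as its braid monodromy, so there is a natural
map $U\to H$.

\begin{main}
The map $U\to H$ is $\lceil m/d\rceil$-connected. That is, it is bijective on $\pi_i$ for
$i<\lceil m/d\rceil$ and surjective for $i=\lceil m/d\rceil$.
\end{main}

Since $H$ is aspherical, this has consequences for both sides.

\begin{thm}\label{stab}
For $p\in U$ the image of $\pi_1(U,p)\to\br_n$ is the Hurwitz stabiliser
$\stab_{\phi_p}$. It is conjugate to the stabiliser of the $m$-fold repetition of
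$(\s_1,\dots,\s_{d-1})$. If $m>d$, then
$$
\pi_1(U,p)\;\cong\;\stab_{\phi_p},\qquad\quad \pi_i(U)=0\quad\text{for }2\leq i<c,
$$
and the stabiliser is finitely presented, indeed of type $F_c$.
\end{thm}

Generators of bifurcation braid monodromy groups are given in \cite{L1} for $d=3$ and in
\cite{L3} for general Brieskorn--Pham polynomials.

Now let $d=2g+1$ and let $m$ be an even multiple of $d$. For $p\in U$ the equation
$z^2=p(x,y)$ defines a Lefschetz fibration $X_p\to\PP$ of genus $g$ with $n$ singular
fibres and a section of Weierstrass points at $y=\infty$.

\begin{thm}\label{hyper}
A mapping class of the sphere punctured at the singular values of $X_p$ is the monodromy
of a loop in $U$ if and only if it is induced by a diffeomorphism of $X_p$ which preserves
the fibration, the section, and the orientations of base and fibres. For $g=1$ the
condition on the section can be dropped.
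\end{thm}

The assertion on $\pi_0$ in the main theorem is a braid version of the symplectic
isotopy problem and is not new. For $d=3$ it goes back to Livne and Moishezon \cite{Mo}.
The isotopy problem for smooth plane curves was solved up to degree $17$ by Siebert and
Tian \cite{ST}, and recently in all degrees by Gu, as reported in \cite{LLS}, and by Li, Li
and Sun \cite{LLS}. The latter also classify the fillings of all algebraic links and the
corresponding Hurwitz orbits. These results describe orbits, whereas we are concerned with
stabilisers and higher homotopy groups. Our proof does not use them. The form of the
main theorem is modelled on Segal's theorem on rational functions \cite{Se}. We do not
claim that the range is optimal, and we leave open whether the monodromy is faithful for
$m=d$.\\

As in \cite{ST} we describe a topological curve by an equation $\dbar y=b(x,y)$, and we
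rely on the automatic transversality of scalar equations, due to Gromov \cite{Gr} and
Hofer, Lizan and Sikorav \cite{HLS}. As Donaldson and Smith \cite{DS} do, we view a
multisection as a map to a symmetric product. The main step is to modify the resulting
equation so that it is smooth, integrable transversally to the discriminant, and trivial
for large curves, while it stays regular under any $c$ constraints. Then the topology of
the space of generic solutions changes only along strata of codimension greater than
$c$, and stratified Morse theory \cite{GM} applies.

\section*{Hurwitz spaces}

Let $E\cong\CC^d$ be the space of polynomials $a=y^d+a_1y^{d-1}+\dots+a_d$, let $\Delta$ be
the discriminant, and put $E^\circ=\{\Delta\neq0\}$. This is an aspherical space with
fundamental group $\br_d$. We regard members of $A$ as maps $\CC\to E$. Thus $A=p_0+A_0$,
where $p_0=y^d-x^m$ and $A_0$ consists of the polynomial maps whose $j$-th component has
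degree less than $jm/d$. By $\|p\|$ we denote the Euclidean norm of the coefficients of
$p-p_0$.

Fix $\e_0>0$ so small that for $x\neq0$ the convex set
$$
\{a\,:\,|a_j-p_{0,j}(x)|<\e_0|x|^{jm/d}\text{ for all }j\}
$$
lies in $E^\circ$. A map to $E$ is \emph{standard} on a circle about the origin if its
values there lie in these sets. Members of $A$ are standard on all large circles.

A point of $H$ is the same as an $n$-point set $S$ with a homotopy class of maps
$\CC\setminus S\to E^\circ$ which equal $p_0$ near infinity and send positive meridians to
conjugates of $\s_1$. In particular, suppose that a map $a$ from a disc to $E$ is standard on
the boundary, that $\Delta(a)$ has $n$ simple zeros, and that $a$ is holomorphic near them.
Then $a$ defines a point $[a]\in H$, by linear interpolation to $p_0$ outside the disc.

\begin{description}
\item[Definition:]
A \emph{test family} of dimension $k$ is a map from the ball $B^k$ to $H$ together with a
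lift to $U$ over $\partial B^k$.
\end{description}

We have to show that every test family of dimension $k\leq c$ is homotopic, through test
families, to one for which the lift extends over $B^k$.

\begin{lemma}\label{real}
Up to homotopy a test family is given by $s\mapsto[a_s]$ for a smooth family of smooth maps
$a_s:\CC\to E$ as follows. There is a smooth family $p_s\in A$ with $a_s=p_s$ outside a fixed
compact set, and everywhere if $s$ is near $\partial B^k$. The function $\Delta(a_s)$ has
$n$ simple zeros, and $a_s$ is holomorphic on discs of a fixed radius about them.
\end{lemma}

\proof
We may assume that the data are smooth and that the lift $p_s$ is given on a collar of
$\partial B^k$. Extend it to a smooth map $B^k\to A$, and take a circle enclosing all punctures
beyond which every $p_s$ is standard. Since $E^\circ$ is aspherical, the space of maps from the
punctured disc to $E^\circ$ with given values on this circle has contractible components. So we
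find a family $a_s$ as required on the complement of the punctures.

Let $J$ be the space of pairs $(a,v)$ with $\Delta(a)=0$ and $d_a\Delta(v)\neq0$. It is
homotopy equivalent to the space of holomorphic germs transversal to the discriminant.
Passing to small loops we map it to the component of $\s_1$ in the free loop space of
$E^\circ$. That component is aspherical, and its fundamental group is the centraliser of
$\s_1$. The space $J$ is aspherical too, being equivalent to a circle bundle over a
configuration space. Its fundamental group is the stabiliser in $\br_d$ of the isotopy class
of the arc of $\s_1$. This stabiliser is the centraliser \cite{FRZ}, so our map is a weak
equivalence.

Hence the loops of $a_s$ about each puncture are homotopic, relative to the collar, to the
loops of a family of transversal holomorphic germs. We insert these homotopies on small
annuli, fill in the germs, and smooth the result.
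\qed

\section*{the bifurcation set}

In this section we show that a stratum of codimension at most $c$ imposes conditions over at
most $c$ points of the $x$-line, counted with multiplicity.

\begin{description}
\item[Definition:]
Group the roots of a point of $E$ into \emph{clusters} of equal roots. Nearby polynomials
factorise accordingly. Each factor is determined by its \emph{centre}, the mean of its roots,
and by the coefficients it has when the centre is moved to $0$, which we call
\emph{transversal coordinates}. Together these form a holomorphic \emph{cluster chart}.
\end{description}

In such a chart $\Delta$ is a unit times a function of the transversal coordinates.
For $0\leq j<d$ let $\theta_j$ be the polynomial vector field on $E$ which moves each root
$y_i$ with velocity $y_i^j$. These are the usual logarithmic fields: $\Delta$ divides
$\theta_j\Delta$. By the Chinese remainder theorem the centre directions of a cluster chart
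are holomorphic combinations of the $\theta_j$.

Let $a:(\CC,0)\to E$ be a holomorphic germ such that $\Delta(a)$ has finite order $\nu$, and
put $\cO=\CC\{x\}$. The roots $y_i$ are Puiseux series, and a variation $v\in\cO^d$ of $a$
induces variations $\dot y_i$ of the roots. We define
\begin{eqnarray*}
\cT&=&\cO^d\big/\langle\theta_0(a),\dots,\theta_{d-1}(a),a'\rangle_\cO,\\
\Lambda&=&\{v\in\cO^d\,:\,\dot y_i=O(1),\ \dot y_i-\dot y_j=O(y_i-y_j)\text{ for all }i,j\},\\
K&=&\Lambda+\CC a'.
\end{eqnarray*}
The module $\Lambda$ contains the $\theta_j(a)$ and $xa'$. So $K$ is a submodule and
$\cO^d/K$ is a quotient of $\cT$.

\begin{lemma}\label{local}
The module $\cT$ is annihilated by $x^\nu$ and by $x^\mu$, where $\mu=\dim\cO^d/K$.
\end{lemma}

\proof
We may assume $\nu>0$. Write $P(y)$ for the polynomial $a(x)$. Let $e$ be the largest of the
numbers $\ON{ord}P_y(y_i)=\sum_{j\neq i}\ON{ord}(y_i-y_j)$, attained for $i=1$ say. Then
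$e\leq\nu/2$, with equality only if exactly one pair of roots coincides at $x=0$.

A variation $\dot P$ induces $\dot y_i=-\dot P(y_i)/P_y(y_i)$. These values are interpolated by
the polynomial
$$
-\sum_i\frac{\dot P(y_i)}{P_y(y_i)^2}\,\frac{P(y)}{y-y_i}\,.
$$
If $x^{\lfloor2e\rfloor}$ divides $\dot P$, its coefficients are single valued and of order
greater than $-1$, hence holomorphic. So $x^{\lfloor2e\rfloor}$ annihilates $\cT$, which gives
the first claim.

Next take a basis of $\Lambda$ and form the matrix of the induced $\dot y_i$. Subtracting the
first row from the others shows that its determinant has order at least $e$. The Jacobian of
the map from roots to coefficients has order $\nu/2$. Therefore
$$
\mu+1\;\geq\;\dim\cO^d/\Lambda\;\geq\;e+\nu/2 .
$$
If $e<\nu/2$ we get $\mu\geq\lfloor2e\rfloor$. Otherwise $\mu\geq\nu-1$, and the only
transversal coordinate is the square of the difference of the two roots. It has order $\nu$,
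so $\cT\cong\cO/x^{\nu-1}$.
\qed

We need a space which unfolds all these germs at once. Let $Y$ be the variety of pairs
$w=(Q,a)$, where $Q\in\CC[x]$ is monic of degree $n$, the map $a:\CC\to E$ is polynomial of
degree less than $2n$, and $\Delta(a)=Qu$ with $u$ prime to $Q$. The projection to $a$ is a
local biholomorphism. Thus $Y$ is smooth, and
$$
T_wY=(\CC[x]/Q^2)^d .
$$
Let $Z\subset Y$ be the hypersurface where $Q$ has a multiple zero. Then $A$ embeds in $Y$
with $U=A\setminus Z$. We stratify $Y$ by $Y\setminus Z$ and the canonical Whitney
stratification of $Z$, which is invariant under local biholomorphisms preserving $Z$
\cite{Te}.

Let $\cT_w$ be the direct sum of the modules $\cT$ at the zeros of $Q$. By lemma \ref{local}
there is a surjection $T_wY\to\cT_w$ which vanishes on multiples of $Q$. Let
$K_w\subset T_wY$ be the submodule of vectors which lie in $K$ at each zero.

\begin{lemma}\label{tangent}
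\begin{enumerate}
\item The kernel of $T_wY\to\cT_w$ is tangent to the stratum through $w$.
\item A complex submanifold $S\subset Y$ satisfies $T_wS\subset K_w$ on an open dense subset.
\end{enumerate}
\end{lemma}

\proof
A vector in the kernel has the form $\sum\xi_j\theta_j(a)+\xi a'$ modulo $Q^2$, with polynomials
$\xi_j,\xi$. If we keep these fixed, the same formula defines a holomorphic vector field on $Y$.
Differentiating $\Delta(a)=Qu$ gives $\dot Q\equiv\xi Q'$ modulo $Q$. So $Q$ moves along a
logarithmic field, and the flow preserves $Z$ and its strata.

On an open dense subset of $S$ the zeros of $Q$ vary holomorphically with constant
multiplicities. Translate one of them to $x=0$, which changes tangent vectors by constant
multiples of $a'$. Now $\Delta(a)$ is $x^\nu$ times a unit throughout the family. So the roots
are holomorphic in $x^{1/d!}$ and the parameter, and each $y_i-y_j$ is a fixed power of $x$
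times a unit. The derivatives with respect to the parameter therefore lie in $\Lambda$.
\qed

\begin{description}
\item[Definition:]
A \emph{limit plane} at $w\in Y$ is a limit of tangent spaces to a stratum of complex
codimension at most $c$, taken at points which converge to $w$.
\end{description}

\begin{lemma}\label{limit}
For each limit plane $\Theta$ at $w$ there is a monic polynomial $q$ of degree $c$ such that
$\Theta$ contains the kernel of $T_wY\to\cT_w/q\cT_w$.
\end{lemma}

\proof
At a general point $w'$ of the stratum $S$ in question, $K_{w'}$ has codimension at most $c$ by
lemma \ref{tangent}. By lemma \ref{local} some monic $q$ of degree $c$ annihilates $\cT_{w'}$, and
we can choose its zeros among those of $xQ$. Hence $q\,T_{w'}Y\subset T_{w'}S$. Along a
subsequence these polynomials converge, and the limit satisfies $q\,T_wY\subset\Theta$. Moreover
$\Theta$ contains the kernel of $T_wY\to\cT_w$, by lemma \ref{tangent} and Whitney's
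condition~(a).
\qed

\begin{prop}\label{lef}
If $W$ is a sufficiently small ball about $p_0$ in $Y$, the pair $(W\setminus Z,\,W\cap U)$ is
$c$-connected.
\end{prop}

\proof
We have $2m/d>c$. So all components of a vector in $A_0$ except the first can be arbitrary
polynomials of degree at most $c$. The first component of $\theta_0$ is the constant $-d$. Hence
$A_0$ maps onto $\cT_w/q\cT_w$ whenever $w\in A$ and $q$ is monic with $\deg q\leq c+1$.

Let $\Sigma\subset A$ be the constructible set where $A$ is not transversal to the stratification.
If $K_w$ has codimension at most $c+1$, then $A_0$ maps onto $\cT_w$ by lemma \ref{local}, and
$w\notin\Sigma$ by lemma \ref{tangent}. For $w\in\Sigma$ the module $T_wY/K_w$ therefore has a
quotient of dimension $c+1$. This quotient is annihilated by a monic polynomial of degree $c+1$,
so $A_0$ maps onto it. By the second part of lemma \ref{tangent}, $\Sigma$ has codimension at least
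$c+1$ in $A$.

A general affine subspace $\Pi\subset A$ of dimension $c+1$ through $p_0$ thus misses the closure of
$\Sigma$ in a punctured neighbourhood of $p_0$. By Sard's theorem it is transversal there to all strata.

The local Lefschetz theorem \cite[II.1.3]{GM} states that the complement of a hypersurface in a
small sphere about a point of a smooth variety is $c$-connected relative to its part in a thin
neighbourhood of any linear section of dimension $c+1$ through that point. By transversality
the neighbourhood may be replaced by the section $\Pi$ itself, and by the conic structure the
sphere may be replaced by the ball. We apply this in $Y$ and in $A$. Both $W\setminus Z$ and
$W\cap U$ are then $c$-connected relative to $W\cap\Pi\setminus Z$, and the claim follows.
\qed

\section*{a Cauchy--Riemann equation for polynomials}

We fix a family $a_s$ as in lemma \ref{real} and an open disc $\Omega$ containing the supports of
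the $a_s-p_s$. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$.

On the support of $\dbar a_s$ the roots $y_i$ of $a_s(x)$ are distinct. So for small $\e$
$$
b_s(x,y)=\sum_i\chi(|y-y_i|/\e)\,\dbar y_i
$$
is smooth with compact support in $\Omega\times\CC$, and the roots satisfy $\dbar y=b_s(x,y)$.
Since $b_s=0$ near $\partial B^k$, we may extend it by zero to all $s$ in a sphere
$S^k\supset B^k$. The vector field which $b_s$ induces on $E$ need not be smooth along the
discriminant. We repair this by collapsing clusters.

\begin{lemma}\label{collapse}
There is a smooth map $r:\CC^d\to\CC^d$ commuting with permutations such that $r-\ON{id}$ and
$Dr$ are bounded, and $r(y)=y$ if all $|y_i-y_j|\geq1$. Near any point, $r_i$ depends on $i$ only
through its cluster at that point, and is a smooth function of the polynomial with roots
$y_1,\dots,y_d$.
\end{lemma}

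\proof
For a set $I$ of indices let $z_I$ be the mean of the $y_i$, $i\in I$, and put
$$
|y|_I=\Big(\sum_{l=2}^d\Big|\sum_{i\in I}(y_i-z_I)^l\Big|^{2d!/l}\Big)^{1/(2d!)}.
$$
This is comparable to the diameter of these roots. For a partition $\pi$ and $\lambda>0$ put
$$
\varphi_{\pi,\lambda}=\prod_{I\in\pi}\chi\big(|y|_I/\lambda\big)
\prod_{I\neq I'\in\pi}\Big(1-\chi\big(|z_I-z_{I'}|/(C\lambda)\big)\Big),
$$
with $C$ so large that on the support roots in different blocks are distinct.

Let $\lambda$ range over $N^{-2},N^{-4},\dots,N^{-2d^2}$ with $N$ large. For each $y$ one of the
intervals $[\lambda/N,\lambda N)$ contains none of the distances $|y_i-y_j|$. Then
$|y_i-y_j|<\lambda/N$ defines a partition $\pi$ with $\varphi_{\pi,\lambda}(y)=1$. So we can set
$$
r=\sum\varphi_{\pi,\lambda}\ON{pr}_\pi\Big/\sum\varphi_{\pi,\lambda},
$$
where $\ON{pr}_\pi$ replaces each root by the mean of its block.

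The $\varphi_{\pi,\lambda}$ have bounded derivatives, and $\ON{pr}_\pi-\ON{id}$ is bounded on their
supports. Only the partition into singletons contributes if all distances are at least $1$. Near a
given point only those partitions contribute whose blocks are unions of its clusters. This gives all
assertions.
\qed

Take $R\geq1\geq\delta>0$ and put $r_\delta(y)=\delta r(y/\delta)$. For $\tau=(s,t)\in S^k\times\RR$
we define a vector field on the space of roots by
$$
\tilde V_\tau(x,y)_i=\big(1-\chi(4t^2)\big)\,\chi\big(|r_\delta(y)|/R\big)\,b_s\big(x,r_\delta(y)_i\big).
$$
Its derivative in $y$ is bounded independently of $R$ and $\delta$. It descends to a smooth vector
field $V_\tau(x,\cdot)$ on $E$, supported in a ball $|a|\leq R_0/2$. In a small cluster chart
$V_\tau$ has centre components only. From now on all cluster charts are taken that small.

Let $\cC$ be the Cauchy transform, so that $\dbar\cC\gamma=\gamma$. For $\gamma\in L^4$ with compact
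support, $\cC\gamma$ is H\"older continuous of exponent $1/2$ and is $O(1/|x|)$. For bounded $\gamma$
which vanishes off a set $F$ we have
\begin{equation}\label{area}
\sup|\cC\gamma|\;\leq\;C\,(\ON{area}F)^{1/2}\sup|\gamma| .
\end{equation}
We consider maps $a=p+\cC\gamma$ with $p\in A$ and $\gamma\in L^4(\Omega,\CC^d)$. With a further
constant $0<\ell\leq1$ our equation is
\begin{equation}\label{cr}
\dbar a=\kappa\,V_\tau(x,a),\qquad
\kappa(x)=\chi\Big(\frac1{\pi\ell^2R_0^2}\int_{|x'-x|<\ell}|a(x')|^2\Big).
\end{equation}
The factor $\kappa$ switches the perturbation off where the curve is steep. Solutions are smooth by
elliptic regularity, and they have the following properties.

\begin{enumerate}
\item[(S1)] The supremum and the H\"older norm of $a-p$ are bounded independently of $\tau,p,\ell$.
Solutions with $|t|$ and $\|p\|$ below given bounds form a relatively compact set.
\item[(S2)] In a cluster chart the transversal coordinates of $a$ are holomorphic. So $\Delta(a)$ is
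locally a holomorphic function times a smooth unit. By its behaviour at infinity it has $n$ zeros,
counted with multiplicity.
\item[(S3)] If $|t|\leq1/2$, or if $\|p\|$ exceeds a bound depending on $\ell$, then $a=p$ is the only
solution with the given $\tau,p$. In the second case (S1) forces $\kappa=0$ on $\Omega$.
\end{enumerate}

Let $\cV$ be the space of maps $v:\CC\to\CC^d$ of class $W^{1,4}_{loc}$ which are holomorphic near
infinity with $v_j=o(|x|^{jm/d})$. Those with $\dbar v\in L^4(\Omega)$ are exactly the variations of
$a=p+\cC\gamma$. The linearisation of (\ref{cr}) at a solution, for fixed $\tau$, is the real linear
operator
$$
\cL v=Lv-\kappa'(v)V_\tau,\qquad\text{where}\quad Lv=\dbar v-Mv,\quad M=\kappa\,D_aV_\tau .
$$
Here $\kappa'(v)$ is the variation of $\kappa$. With $C$ independent of $\ell$ it satisfies
\begin{equation}\label{kappa}
|\kappa'(v)(x)|\;\leq\;C\sup_{|x'-x|\leq\ell}|v(x')| .
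\end{equation}
The operator $L$ has the same form in all holomorphic coordinates on $E$. In a cluster chart $M$
takes values in the centre directions.

The \emph{transversal part} of $v$ at $x_0$ is the germ of its transversal components in the cluster
chart at $a(x_0)$. It is holomorphic if $Lv$ has only centre components near $x_0$, in particular if
$\cL v=0$.

\begin{prop}\label{reg}
The constants $R,\delta,\ell$ can be chosen so that $a_s$ solves (\ref{cr}) for $\tau=(s,1)$ and so
that for every solution:
\begin{enumerate}
\item The image of $\cL$ on $\cV$ contains $L^4(\Omega)$.
\item For each monic $q$ of degree $c$, the transversal parts of an element of $\ker\cL$ at the zeros
of $\Delta(a)$ can be prescribed arbitrarily modulo $q$.
\end{enumerate}
\end{prop}

We shall derive this from two properties, to be checked for all monic $q$ of degree at most $c$.
\begin{enumerate}
\item[(P1)] For each $\gamma\in L^4$ with compact support there is a continuous $u$ with $qu\in\cV$ and
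$L(qu)=q\gamma$.
\item[(P2)] For each $v\in\cV$ there is $v_1\in\cV$ with $\cL(v+v_1)=Lv$ whose transversal parts are
holomorphic and divisible by $q$.
\end{enumerate}
Note that $L(qu)=q(\dbar u-M_qu)$, where $M_q=q^{-1}Mq$ has pointwise the same norm as $M$.

We begin with a form of automatic transversality which tolerates both a small coupling of the sheets
and a degeneration of the covering.

\begin{lemma}\label{vanish}
Given $C_0$ there is $\e>0$ with the following property. Let $\zeta$ be a bounded function of class
$W^{1,4}_{loc}$ on a $d$-sheeted unramified covering of the complement of at most $n$ points in $\CC$,
with local branches $\zeta_i$. Suppose that $\zeta$ tends to $0$ over infinity and that
$$
|\dbar\zeta_i|\;\leq\;1_\Omega\big(C_0|\zeta_i|+h\max_j|\zeta_j|\big),\qquad
0\leq h\leq C_0,\quad\int_\Omega h\leq\e .
$$
Then $\zeta=0$.
\end{lemma}

\proof
Otherwise take counterexamples with $\e\to0$ and $\sup|\zeta|=1$. The power sums $\sum_i\zeta_i^l$,
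$1\leq l\leq d$, are bounded and tend to zero at infinity. So they are the Cauchy transforms of their
$\dbar$-derivatives, which are uniformly bounded and supported in $\overline\Omega$. Along a
subsequence they converge uniformly on $\CC$, and not all limits vanish.

We may assume that the punctures converge in $\PP$ and that the coverings stabilise over compact subsets
of the complement of the limit points. By the interior elliptic estimate a subsequence of the functions
converges locally uniformly, and weakly in $W^{1,4}_{loc}$. The limit $\zeta$ is bounded and satisfies
$|\dbar\zeta|\leq C_01_\Omega|\zeta|$. Its power sums show that it is non-zero and tends to $0$ over
infinity.

On the compactified covering we thus have $\dbar\zeta=\alpha\zeta$ for a bounded $(0,1)$-form $\alpha$,
the singularities being removable. So on each component $\zeta$ is a holomorphic section of a line
bundle of degree zero. Each component contains a point over infinity, where $\zeta$ vanishes. Hence
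$\zeta=0$, a contradiction.
\qed

\begin{lemma}\label{small}
If $R$ is large and then $\delta$ is small, every solution of $\dbar a=V_\tau(x,a)$ satisfies (P1),
where $L$ is formed with $\kappa=1$.
\end{lemma}

\proof
Let $e=\deg q$ and let $\Omega'\supset\Omega$ be any disc. We take $u=u_0+\cC\gamma_0$, where
$\gamma_0\in L^4(\Omega')$ and the $j$-th component of $u_0$ is a polynomial of degree less than
$jm/d-e$. Then $qu\in\cV$, because $e-1<m/d$. It suffices to show that the Fredholm operator
$(u_0,\gamma_0)\mapsto\gamma_0-M_qu$ maps onto $L^4(\Omega')$.

Let $\eta\in L^{4/3}(\Omega')$ annihilate its image under the pairing $\ON{Re}\int\eta\cdot\gamma$.
Varying $\gamma_0$ gives $\eta=-\cC(M_q^*\eta)$. This formula extends $\eta$ to a map of class
$W^{1,4}_{loc}$ on $\CC$. Varying $u_0$ shows that the $j$-th component of $M_q^*\eta$ has vanishing
moments against $x^i$ for $0\leq i<jm/d-e$. Hence $\eta_j=O(|x|^{e-1-jm/d})$.

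Off the zeros of $\Delta(a)$ we express the covector $\eta$ in root coordinates:
$$
\zeta_i=\sum_j\eta_j\,\frac{\partial a_j}{\partial y_i}=O\big(|x|^{e-1-m/d}\big).
$$
This is a bounded function on the covering given by the roots, and it tends to zero over infinity. It
satisfies the adjoint equation in these coordinates,
$$
\dbar\zeta=-(q^{-1}D_y\tilde V_\tau\,q)^*\zeta .
$$
Let $F_\delta$ be the set of $x$ such that $(x,a(x))\in\ON{supp}V_\tau$ and two roots are at distance at
most $\delta$. Off $F_\delta$ the matrix $D_y\tilde V_\tau$ is diagonal, with real linear entries, up to an
error $O(1/R)$. So the inequality of lemma \ref{vanish} holds with $h=C(1/R+1_{F_\delta})$ and with
constants independent of $R,\delta,q$ and $a$.

It remains to bound the area of $F_\delta$. By equivariance $|\tilde V_i-\tilde V_j|\leq C|y_i-y_j|$.
So $\alpha=\dbar\Delta(a)/\Delta(a)$ is uniformly bounded and vanishes off $\Omega$. Therefore $\Delta(a)$ is
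a fixed non-zero constant times $Q\exp(\cC\alpha)$, with $Q$ monic of degree $n$. On $F_\delta$ the roots
are $O(R)$, whence $|Q|\leq C(R)\delta^2$. Thus $F_\delta$ lies in $n$ discs of radius $(C(R)\delta^2)^{1/n}$.
For large $R$ and then small $\delta$, lemma \ref{vanish} gives $\zeta=0$, hence $\eta=0$.
\qed

We fix $R,\delta$ as in this lemma and such that $\dbar a_s=V_{(s,1)}(x,a_s)$. The following local
solvability is a consequence of (\ref{area}) and a Neumann series in the centre coordinates.

\begin{enumerate}
\item[($*$)] Suppose a solution maps a disc of sufficiently small radius $\rho$ into a fixed compact
part of a cluster chart. If $\gamma$ is bounded with centre components only, then $L\xi=\gamma$ has a
solution on the disc with centre components only. It is linear in $\gamma$ and satisfies
$|\xi|\leq C\rho\sup|\gamma|$.
\end{enumerate}

\begin{lemma}\label{large}
There are $N_0$ and $\ell_0$ such that for $\ell\leq\ell_0$ every solution of (\ref{cr}) with
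$\|p\|\geq N_0$ satisfies (P1) and (P2).
\end{lemma}

\proof
All constants below are independent of $\ell$, $q$ and the solution. Let $F$ be the set of $x\in\Omega$ with
$|a(x)|\leq R_0/2$ at which the argument of $\chi$ in (\ref{cr}) is at most $2$. Both $M$ and
$\kappa'(v)V_\tau$ vanish off $F$. By (S1) the polynomial $p$ is uniformly bounded on $F$. So the area of $F$
tends to zero uniformly as $\|p\|\to\infty$.

By (\ref{area}), for large $N_0$ the equation $u=\cC(\gamma+M_qu)$ has a unique bounded solution, and
\begin{equation}\label{neu}
\sup|u|\;\leq\;2\sup|\cC\gamma| .
\end{equation}
This proves (P1).

On a disc of radius $\ell$ about a point of $F$ the mean of $|p|^2$ is bounded. As the degree of $p$ is bounded,
$|p'|\leq C/\ell$ there. In view of (S1) there is then $0<\e_1<1$ such that ($*$) applies to each disc of radius
at most $\e_1\ell$ which meets $F$, with one of finitely many fixed charts.

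Put $\rho=\e_2\ell$. Start with the discs of radius $\rho$ about the zeros of $q$, and merge two discs whenever
their triples meet. We obtain at most $c$ discs $D_j$ which cover the zeros, have radii between $\rho$ and a
bounded multiple of $\rho$, and have disjoint triples $3D_j$. We fix $\e_2$ so that the triples have radius at
most $\e_1\ell$. Consider the weight
$$
\omega(x)=\prod_{q(z)=0}(\rho+|x-z|),
$$
the zeros being repeated according to multiplicity. It varies by a bounded factor on each disc of radius
$\ell$. We have $|q|\leq\omega$ everywhere and $\omega\leq2^c|q|$ off the discs $2D_j$.

Let $\lambda$ be a real function which vanishes off $F$, with $|\lambda|\leq\omega$. On each $3D_j$ which meets
$F$ we solve $L\xi_j=\lambda V_\tau$ by ($*$), so that $|\xi_j|\leq C\ell\omega$. On the others we put
$\xi_j=0$. Let $\beta_j$ be supported in $3D_j$ and equal to $1$ on $2D_j$, with $|d\beta_j|\leq C/\ell$. Then
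$$
\lambda V_\tau-L\Big(\sum\beta_j\xi_j\Big)
=\Big(1-\sum\beta_j\Big)\lambda V_\tau-\sum(\dbar\beta_j)\,\xi_j
$$
vanishes on the $2D_j$ and is bounded by $C\omega$. So it equals $q\gamma$, where $|\gamma|\leq C$ and $\gamma$
vanishes off $F\cup\bigcup3D_j$. With $u$ as in (\ref{neu}) we put $G\lambda=\sum\beta_j\xi_j+qu$. This is linear
in $\lambda$, and
$$
L(G\lambda)=\lambda V_\tau,\qquad|G\lambda|\;\leq\;C\big(\ell+(\ON{area}F)^{1/2}\big)\,\omega .
$$
The first equation shows that the transversal parts of $G\lambda$ are holomorphic. Those of $\beta_j\xi_j$ vanish,
since the clusters at any point of a chart refine the clusters of the chart. So the transversal parts of
$G\lambda$ are $O(q)$ and hence divisible by $q$.

By (\ref{kappa}), for large $N_0$ and small $\ell_0$ the map $\lambda\mapsto1_F\,\kappa'(G\lambda)$ is a
contraction for the norm $\sup|\lambda|/\omega$. Given $v$, we solve
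$\lambda=1_F(\kappa'(v)+\kappa'(G\lambda))$. Then $v_1=G\lambda$ is as required in (P2).
\qed

\proof[ of prop.\ \ref{reg}]
Enlarge $N_0$ so that all $\|p_s\|\leq N_0$. By (S1) the solutions with $\|p\|\leq N_0$ and the maps $a_s$ are
equicontinuous on compact sets, uniformly in $\ell$. So we can fix $\ell\leq\ell_0$ such that for all these maps
$\kappa=1$ and $\kappa'=0$ at every $x\in\Omega$ with $|a(x)|\leq R_0/2$. Then the $a_s$ solve (\ref{cr}). For
$\|p\|\leq N_0$ we have $\cL=L$, so (P2) is trivial, and (P1) holds by lemma \ref{small}. With lemma \ref{large}
both properties hold for all solutions. The first claim follows from the case $q=1$.

For the second claim consider a prescribed holomorphic transversal germ at a zero of $\Delta(a)$. Its image
under $L$ has centre components only. By ($*$) we can add centre components to get a local solution of $Lv=0$.
We cut it off in a disc which contains no further zero of $q\Delta(a)$, and we sum over the zeros of $\Delta(a)$.
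For the resulting $v$ the error $Lv$ vanishes near all zeros of $q\Delta(a)$. So (P1) gives $u$ with $L(v-qu)=0$.
At the zeros of $\Delta(a)$ the transversal parts of $qu$ are holomorphic and $O(q)$, hence divisible by $q$.
Finally (P2) corrects $v-qu$ to an element of $\ker\cL$ with the same transversal parts modulo $q$.
\qed

\section*{deformation to algebraic families}

By prop.\ \ref{reg} and the implicit function theorem the solutions $(\tau,a)$ of (\ref{cr}) form a manifold $\cX$
of finite dimension, on which $\tau$ is a submersion. By elliptic regularity $a(x)$ is smooth on $\cX\times\CC$.
We choose $N_1>N_0$ such that (S3) applies for $\|p\|>N_1-1$.

To compare $\cX$ with $Y$ we make the centres holomorphic as well.

\begin{lemma}\label{natural}
There is a smooth family of maps $a^\natural:\CC\to E$, parametrised by $\cX$ and obtained by displacing the roots
$y_i$ of $a$ to roots $y_i^\natural$, with the following properties.
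\begin{enumerate}
\item $|(y_i^\natural-y_j^\natural)-(y_i-y_j)|\leq|y_i-y_j|/2$.
\item Near each point of $\{\Delta(a)=0\}\subset\cX\times\CC$ the map $a^\natural$ is holomorphic in $x$ and has the
same transversal coordinates as $a$.
\item $a^\natural(x)=a(x)$ if $x$ has distance at least $1$ from the zeros of $\Delta(a)$. Moreover $a^\natural=a=p$
on a neighbourhood of the set where $|t|\leq1/4$ or $\|p\|\geq N_1$.
\end{enumerate}
\end{lemma}

\proof
Given a point of $\cX$, choose small disjoint discs about the zeros $x_0$ of its discriminant. In each choose a
cut-off function $\beta$ equal to $1$ near $x_0$. For nearby solutions displace each cluster $I$ by
$\beta\cdot(z_I^0-z_I)$, where $z_I$ is its centre and $z_I^0$ is the centre for the given solution at $x_0$. Where
$\beta=1$ the centres become constant, so the new map is holomorphic by (S2). The displacements are small compared
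with the distances between clusters. So the first two properties hold on a neighbourhood in $\cX$.

Where $|t|<1/2$ or $\|p\|>N_1-1$ we may use the displacement zero. We now average the displacements by a partition of
unity on $\cX$, chosen to ensure the third property. The first property is convex. Locally each displacement, and hence
the average, translates the clusters by smooth functions. So $a^\natural$ is smooth and the transversal coordinates are
unchanged. Near the zeros the new roots are averages of multivalued holomorphic functions of $x$, so $a^\natural$ is
holomorphic there.
\qed

By the first property $\Delta(a^\natural)$ and $\Delta(a)$ have the same zeros. If these are simple, linear interpolation
of the roots shows $[a^\natural]=[a]$.\\

\proof[ of the main theorem]
Let the test family have dimension $k\leq c$. The positive reals act on $Y$ by
$$
a_j(x)\mapsto\varrho^{-jm/d}a_j(\varrho x),\qquad Q(x)\mapsto\varrho^{-n}Q(\varrho x).
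$$
This scaling preserves the strata and contracts $A$ to $p_0$. Take $W$ as in prop.\ \ref{lef} and so small that for
$(Q,a)\in W$ the map $a$ is standard on the unit circle and the zeros of $\Delta(a)$ in the unit disc are exactly
those of $Q$. For small $W$ the resulting map $W\setminus Z\to H$ extends the given map on $W\cap U$.

Let $\cX_1\subset\cX$ be the relatively compact set where $|t|<2$ and $\|p\|<N_1+1$. Choose $\varrho$ so large that
scaling by $\varrho$ takes the ball $\|p\|\leq N_1+1$ into $W$, and that on the closure of $\cX_1$ all $a^\natural$ are
standard on all circles of radius at least $\varrho$. We thicken $\cX_1$ to
$$
\cM=\cX_1\times\{h\,:\,|h|<2\e\},
$$
where $h:\CC\to\CC^d$ is polynomial of degree less than $2n$. For small $\e$ the map $a^\natural+h$ is standard on
$|x|=\varrho$. Its discriminant has $n$ zeros inside this circle, and it is holomorphic near them. Let $Q$ be the monic
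polynomial with these zeros. Hermite interpolation defines a smooth map
$$
\Phi:\cM\to Y,\qquad(\tau,a,h)\mapsto\big(Q,\ a^\natural+h\bmod Q^2\big).
$$
On $\cM^\circ=\cM\setminus\Phi^{-1}(Z)$ the class $[a^\natural+h]$ defines a map to $H$.

Modulo $Q$ the derivative of $\Phi$ is the variation of $a^\natural+h$. A variation of $h$ which is divisible by $Q$
does not change $Q$ to first order, and so it is mapped to itself. Thus the derivative with respect to $h$ is bijective and
$\Phi$ is a submersion. We pull back strata and limit planes to $\cM$.

\medskip\noindent
\emph{Claim. For small $\e$ the differential of $(t,h)$ is surjective on each limit plane in $\cM$. Where
$\|p\|\geq N_1$ the same holds for $(t,h,\|p\|)$.}
\medskip

The limit planes form a closed subset of a Grassmann bundle, and surjectivity is an open condition. So it suffices to
consider the points of the compact closure of $\cX_1$, with $h=0$. Let $w$ be the image of such a point and take $q$ from
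lemma \ref{limit}. By lemma \ref{local} the module $\cT_w$ may be computed from $a^\natural$ instead of its remainder
modulo $Q^2$. Centre directions vanish in $\cT_w$. By lemma \ref{natural} the class of a variation of $a^\natural$ is therefore
given by the transversal parts of the variation of $a$. Hence $\ker\cL$ maps onto $\cT_w/q\cT_w$, by prop.\ \ref{reg}.

Now take any tangent vector with prescribed variations of $t$ and $h$. By adding an element of $\ker\cL$ we can make its
class in $\cT_w/q\cT_w$ vanish, and then it lies in the limit plane. Where $\|p\|\geq N_1$, the solutions are the polynomials
$p$ and $\Phi(\tau,p,0)=p$. There the infinitesimal scaling of $p$ is tangent to the stratum, so it lies in each limit
plane. It changes $\|p\|$ but neither $t$ nor $h$. This proves the claim.

\medskip
Let $\psi$ be a smooth function which vanishes on $[0,N_1]$, has positive derivative on $(N_1,N_1+1)$, and tends to
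infinity at $N_1+1$. Put
$$
f=t^2+|h|^2/\e^2+\psi(\|p\|).
$$
The set $\{f\leq3\}$ is compact. By the claim, $df$ vanishes on no limit plane where $f>0$. Locally the stratification
of $\cM$ is diffeomorphic to the product of a complex analytic one with a Euclidean space. So on $\{f\leq3\}$ we can
approximate $f$ in the $C^2$ topology by a stratified Morse function $\tilde f$ \cite[I.2]{GM}. Choose regular values $\alpha$
near $1/32$ and $\beta$ near $2$. For a close approximation all critical points with values in $[\alpha,\beta]$ lie on strata
of complex codimension greater than $c$.

We use Morse theory for the open stratum \cite[I.10, II.3, II.4]{GM}. At a critical point its sublevel set changes by
attaching the product of the tangential and the normal Morse data. The normal data depend only on a normal slice and
on the non-degenerate covector, so they may be computed in $Y$. For the complement of a hypersurface in a complex
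manifold, the normal data at a stratum of complex codimension $j$ form a $(j-1)$-connected pair. Consequently
$$
\big(\cM^\circ\cap\{\tilde f\leq\beta\},\ \cM^\circ\cap\{\tilde f\leq\alpha\}\big)
$$
is $c$-connected.

The test family lifts to $\cM^\circ\cap\{f\leq1\}$ by $s\mapsto((s,1),a_s,0)$. For $s\in\partial B^k$ the polynomial $p_s$ is
a solution for every $t$. So we can add a collar along which $t$ decreases to $0$ while the class in $H$ stays constant.
The boundary now lies in $\{f=0\}$. As $k\leq c$, the lift is homotopic in $\cM^\circ$, relative to the boundary, to a map into
$\{f\leq1/16\}$. There $|t|\leq1/4$, hence $a^\natural+h=p+h$ is a polynomial map.

If $\e$ was chosen small, scaling by $\varrho$ takes this family into $W\setminus Z$ and its boundary into $W\cap U$. Scaling
gradually, and shrinking the disc $|x|\leq\varrho$ accordingly, gives a homotopy of test families. Finally prop.\ \ref{lef}
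deforms the family into $U$ relative to its boundary.
\qed

\section*{Hurwitz stabilisers and mapping classes}

It remains to translate the main theorem into the language of groups.\\

\proof[ of theorem \ref{stab}]
The space $U$ is connected, hence so is $H$. In particular $\phi_p$ lies in the Hurwitz orbit of the $m$-fold repetition of
$(\s_1,\dots,\s_{d-1})$. As a covering of a configuration space $H$ is aspherical, with fundamental group
$\stab_{\phi_p}\subset\br_n$. We always have $c\geq1$, and $c\geq2$ if $m>d$. This gives the assertions on homotopy groups.
The variety $U$ has the homotopy type of a finite complex, and up to homotopy $H$ arises from it by attaching cells of
dimension greater than $c$. So the stabiliser has a classifying space with finite $c$-skeleton.
\qed

For $d=2g+1$ and $m/d$ even, $X_p$ is the double cover of the Hirzebruch surface ${\mathbf F}_{m/d}$ branched along the curve
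$p=0$ and the negative section. Its monodromy $\psi_p$ takes values in the mapping class group of a surface of genus $g$ with
a marked point. It is obtained from $\phi_p$ by lifting braids to the double cover.

By Birman and Hilden \cite{BH}, cf.\ \cite[9.4]{FM}, the lifting homomorphism on $\br_d$ has as its kernel the central
subgroup generated by the square of the full twist. Its image $\Gamma$ is the centraliser of the hyperelliptic involution. This
involution is the only non-trivial central element of $\Gamma$, so $\Gamma$ is its own normaliser. The entries of $\phi_p$
generate $\br_d$, so $\psi_p$ has image $\Gamma$.\\

\proof[ of theorem \ref{hyper}]
Along a loop in $U$ the branch curves are smooth with simple vertical tangents in distinct fibres. So they are carried along
by an isotopy of the Hirzebruch surface which preserves the ruling and the negative section. Its lift to the double cover gives
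the required diffeomorphism.

Conversely let a diffeomorphism be given, covering a map $\varphi$ of the base. After an isotopy $\varphi$ is the identity on a
disc about $\infty$, in which we choose the base point. The mapping class induced on the fibre over the base point conjugates
$\psi_p$ to $\psi_p\circ\varphi_*$. So it normalises $\Gamma$ and therefore belongs to $\Gamma$. By dragging the disc around a loop
with suitable monodromy we make this mapping class trivial. This does not change the class of $\varphi$ on the punctured sphere.

Now $\varphi$ defines a braid which stabilises $\psi_p$. As in \cite{L1} it stabilises $\phi_p$ too: it changes the entries by central
factors only, and these are trivial because all entries have exponent sum one. By theorem \ref{stab} the braid is the monodromy of
a loop in $U$.

For $g=1$ forgetting the marked point does not change the mapping class group, so the section is not needed in this argument.
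\qed

\end{document}
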